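\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
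\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Fourfold Massey products and function fields of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ we construct a fourfold Massey product modulo $p$ which is defined over $\Q(\zeta_p)(x,y)$ and does not contain $0$, even over $\C(x,y)$. It follows that a function field over an algebraically closed field of characteristic $0$ satisfies the Massey vanishing conjecture modulo $p$ if and only if its transcendence degree is at most $1$. In particular the conjecture fails in cohomological dimension $2$, the smallest dimension in which it can fail. The proof uses an obstruction built from the Picard groups of certain abelian covers, and a Noether--Lefschetz argument which preserves this obstruction on a rational surface.
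\end{abstract}
\maketitle

\section{Introduction}

Few properties are known to hold for all absolute Galois groups, and Massey products supply one of them. Let $F$ be a field with absolute Galois group $G_F$, and let $p$ be a prime. To characters $\chi_1,\ldots,\chi_n\in H^1(G_F,\F_p)$, $n\geq3$, one attaches a subset $\langle\chi_1,\ldots,\chi_n\rangle$ of $H^2(G_F,\F_p)$, their Massey product. The product is \emph{defined} if this set is non-empty. We say that $F$ has the \emph{vanishing $n$-fold Massey product property modulo $p$} if every defined product of length $n$ contains $0$.

M.~J.~Hopkins and K.~G.~Wickelgren \cite{HoW} established this property for $n=3$, $p=2$ and global fields of characteristic $\neq2$. J.~Min\'a\v{c} and N.~D.~T\^an \cite{MT1} proved it for $n=3$, $p=2$ and all fields, and conjectured it for all $n$ and $p$. This is the Massey vanishing conjecture. The case $n=3$ was then settled for all primes in \cite{Ma,EM,MT2}. The case $n=4$, $p=2$ was proved for number fields in \cite{GMT}, and for all fields by A.~Merkurjev and F.~Scavia \cite{MS1}. Y.~Harpaz and O.~Wittenberg \cite{HaW} proved the whole conjecture for number fields. By \cite{Ps,Qu} it also holds when $F$ contains a primitive $p$-th root of unity $\zeta_p$ and the maximal pro-$p$ quotient of $G_F$ is finitely generated.

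Very recently Min\'a\v{c}, T\^an and N.~X.~Tho showed that for odd $p$ the theorem on triple products does not extend to length four over all fields.

\begin{thm}[{\cite[Theorems 1.1 and 1.3]{MTT}}]
Let $p$ be odd. Every field containing $\zeta_p$ has a finitely generated extension of transcendence degree $2p$ without the vanishing fourfold Massey product property modulo $p$. The field $\Q(\zeta_p)$ has such an extension of transcendence degree $2(p-1)$.
\end{thm}

They ask over which fields vanishing survives, and how few variables over a number field are needed for it to fail. In view of the theorem of Harpaz and Wittenberg, one might hope that it survives in cohomological dimension $2$, or at least over $\C(x,y)$. We show that two independent variables already suffice for failure, for every odd $p$. Write $\chi_a$ for the Kummer character of $a$.

\begin{thm}\label{thm:main}
Let $p$ be an odd prime and $k=\Q(\zeta_p)$. There are $a,b,c,d\in k(x,y)^*$ with the following properties.
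\begin{enumerate}
\item The Massey product $\langle\chi_a,\chi_b,\chi_c,\chi_d\rangle$ is defined over $k(x,y)$.
\item Let $K$ be any field containing $k$, let $r\geq0$, and let $F$ be a finite extension of degree prime to $p$ of the rational function field $K(x,y,t_1,\ldots,t_r)$. Then this product does not contain $0$ over $F$.
\end{enumerate}
\end{thm}

This decides the conjecture, at every odd prime, for every function field over an algebraically closed field of characteristic $0$.

\begin{thm}\label{thm:classification}
Let $p$ be an odd prime, and let $F$ be a finitely generated extension of an algebraically closed field $K$ of characteristic $0$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $F$ has the vanishing $n$-fold Massey product property modulo $p$ for all $n\geq3$.
\item[(ii)] $F$ has the vanishing fourfold Massey product property modulo $p$.
\item[(iii)] $\trdeg(F/K)\leq1$.
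\end{enumerate}
\end{thm}

Thus among these fields, triple vanishing extends to the next length only in the trivial case $H^2(G_F,\F_p)=0$. We also obtain the following.

\begin{cor}\label{cor:main}
Let $p$ be an odd prime. The vanishing fourfold Massey product property modulo $p$ fails for each of the following fields.
\begin{enumerate}
\item Every finitely generated extension of transcendence degree at least $3$ of a field of characteristic $0$ containing $\zeta_p$.
\item The fixed field of a Sylow pro-$p$ subgroup of $G_{\C(x,y)}$. Its absolute Galois group is a pro-$p$ group of cohomological dimension $2$.
\end{enumerate}
\end{cor}

Let us describe the method and its sources. If a fourfold product contains $0$ over the function field of a smooth variety $X$, there is a Galois representation into $\U_5(\F_p)$. Its inertia along each divisor commutes with the decomposition group. This forces a certain cohomology class of $X$ to be a sum of transfers of Chern classes from a short list of covers. Transfers of this shape occur in the description of negligible classes by Merkurjev and Scavia \cite{MS3}. Conjugacy classes in the commutator subgroup of the unitriangular group, which produce our list, are used in \cite{HaW}. Our first example, like those of \cite{MS2} and \cite{MTT}, exploits degrees of divisors on a Severi--Brauer variety.

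The obstruction in \cite{MTT} is quadratic, being the degree of a resultant. Ours is linear in divisor classes and compatible with arbitrary pull-backs, and this is what lets us move it to a small field. We first lift the example to an open subset of a projective space, in the spirit of D.~Saltman's lifting property \cite{Sa}. We then restrict it to a rational surface on whose covers no new divisor classes appear. Here we use the argument with pairs of lines due to T.~Graber and J.~Starr \cite{GrS}, which grew out of \cite{GHMS}. The final descent from $\C$ to $\Q(\zeta_p)$ follows the method of T.~Terasoma \cite{Te} and Y.~Andr\'e \cite{An}.

Section~\ref{sec:rep} contains the group theory, and Section~\ref{sec:obs} the obstruction. Section~\ref{sec:ex} gives the first example, which is lifted to projective space in Section~\ref{sec:lift}. Section~\ref{sec:conic} treats sections of abelian schemes over conics. The results above are proved in Section~\ref{sec:proof}, and Section~\ref{sec:further} lists what we do not settle.

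\section{Massey products and unipotent representations}\label{sec:rep}

Throughout, $p$ is an odd prime and $k=\Q(\zeta_p)\subset\C$. All schemes are $k$-schemes, and we identify $\mu_p$ with $\F_p$ by means of $\zeta_p$. Cohomology is \'etale. For complex varieties we freely use the comparison with singular cohomology.

Let $\U_n=\U_n(\F_p)$ be the group of upper unitriangular $n\times n$ matrices. Let $Z$ be the center of $\U_5$ and put $\bar\U_5=\U_5/Z$. The superdiagonal maps $\U_5$ and $\bar\U_5$ onto $A=\F_p^4$. We use Massey products only through the following theorem.

\begin{thm}[{Dwyer \cite[Theorem 2.4]{Dw}; see also \cite[Section 3]{MT1}}]\label{thm:Dwyer}
Let $\chi=(\chi_1,\ldots,\chi_4)\colon G_F\to A$ be a continuous homomorphism. The product $\langle\chi_1,\ldots,\chi_4\rangle$ is defined if and only if $\chi$ lifts to a continuous homomorphism $G_F\to\bar\U_5$. It contains $0$ if and only if $\chi$ lifts to a continuous homomorphism $G_F\to\U_5$.
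\end{thm}

Sign conventions do not matter here, since conjugation by diagonal matrices changes the signs on the superdiagonal at will.

Put $N=\ker(\U_5\to A)$ and $B=N/Z$, so that there is an extension
\begin{equation}\label{eq:ext}
0\to B\to\bar\U_5\to A\to0.
\end{equation}
The group $B$ is an $\F_p$-vector space with basis $e_{13},e_{24},e_{35},e_{14},e_{25}$, the images of the elementary matrices. Write $\bar\tau\in B$ for the image of $\tau\in N$. An element $\sigma=(\sigma_1,\ldots,\sigma_4)\in A$ acts by
\begin{equation}\label{eq:action}
(\sigma-1)\bar\tau=(\sigma_1\tau_{24}-\sigma_3\tau_{13})e_{14}+(\sigma_2\tau_{35}-\sigma_4\tau_{24})e_{25}.
\end{equation}
Hence $(\sigma-1)^2=0$ on $B$. Since $p\geq3$, we get
\begin{equation}\label{eq:norm}
1+\sigma+\cdots+\sigma^{p-1}=(\sigma-1)^{p-1}=0\quad\text{on }B.
\end{equation}

Let $\sC$ be the set of conjugacy classes of the group $N$. The group $A$ acts on $\sC$, and $\tau\mapsto\bar\tau$ induces an equivariant map $\sC\to B$.

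\begin{lem}\label{lem:stab}
Let $\tau\in N$ with $\bar\tau\neq0$, and let $H\subset A$ be the stabilizer of its class in $\sC$. Then $H$ is given by one of the following systems of equations, where $\lambda,\mu\in\F_p$.
\begin{enumerate}
\item[(i)] $\sigma_1+\lambda\sigma_3=\sigma_4+\mu\sigma_2=0$.
\item[(ii)] $\sigma_2=0$, or $\sigma_3=0$, or $\sigma_2=\sigma_3=0$.
\item[(iii)] $\sigma_4+\lambda\sigma_1=0$. In this case $\bar\tau\in B^A$.
\item[(iv)] $\sigma_1=0$. In this case $\bar\tau\in\F_pe_{25}$.
\end{enumerate}
\end{lem}

\begin{proof}
The commutator of $\tau,\tau'\in N$ is the element of $Z$ with corner entry $\tau_{13}\tau'_{35}-\tau'_{13}\tau_{35}$. If $(\tau_{13},\tau_{35})\neq(0,0)$, the class of $\tau$ is therefore $\tau Z$, and $H$ is the stabilizer of $\bar\tau$. By \eqref{eq:action} we are in case (i) if $\tau_{24}\neq0$, and in case (ii) otherwise.

If $\tau_{13}=\tau_{35}=0$, then $\tau$ is central in $N$, and $\sigma$ acts on it by
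\[
\begin{bmatrix}\tau_{14}&\tau_{15}\\ \tau_{24}&\tau_{25}\end{bmat}\longmapsto
\begin{bmatrix}1&\sigma_1\\0&1\end{bmatrix}
\begin{bmatrix}\tau_{14}&\tau_{15}\\ \tau_{24}&\tau_{25}\end{bmatrix}
\begin{bmatrix}1&-\sigma_4\\0&1\end{bmatrix}.
\]
If $\tau_{24}\neq0$, the stabilizer is $\sigma_1=\sigma_4=0$, which falls under (i). Otherwise it is $\sigma_1\tau_{25}=\sigma_4\tau_{14}$. This is (iii) if $\tau_{14}\neq0$, and (iv) if $\tau_{14}=0$.
\end{proof}

In cases (iii) and (iv) the element $\bar\tau$ is central in $\bar\U_5$, but no lift of it is central in $\U_5$. Our obstruction detects exactly this difference between the two groups.

\section{Picard groups and the vanishing property}\label{sec:obs}

Let $X$ be a connected scheme with a homomorphism $\chi\colon\pi_1(X)\to A$, and let $\tilde X\to X$ be the corresponding $A$-torsor. For a subgroup $H\subset A$ put $X_H=\tilde X/H$. The $A$-module $B$ gives a locally constant sheaf on $X$, and the $A$-set $\sC$ gives a finite \'etale cover $X_\sC\to X$. Let
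\[
\eps_X\in H^2(X,B)
\]
be the pull-back of the class of \eqref{eq:ext}. When $X$ is the spectrum of a field, $\eps_X=0$ if and only if the Massey product is defined.

\begin{defn}
Let $J(X)\subset H^2(X,B)$ be the image of the composite
\[
j\colon\Pic(X_\sC)\xrightarrow{\ c_1\ }H^2(X_\sC,\F_p)=H^2(X,\F_p[\sC])\longrightarrow H^2(X,B).
\]
\end{defn}

The cover $X_\sC$ is a disjoint union of covers $X_H$, one for each $A$-orbit in $\sC$. On the cover attached to the class of $\tau$, with stabilizer $H$, we have
\[
j(\sL)=\Cor_{X_H/X}\bigl(c_1(\sL)\cdot\bar\tau\bigr).
\]
The class $\eps_X$ and the map $j$ are compatible with pull-back along any morphism $X'\to X$. In particular,
\begin{equation}\label{eq:functorial}
\eps_{X'}\notin J(X')\quad\Longrightarrow\quad\eps_X\notin J(X).
\end{equation}

\begin{lem}\label{lem:restricted}
If $\sL\in\Pic(X_H)$ is pulled back from $X_{H'}$ for some $H'\supsetneq H$, then $j(\sL)=0$.
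\end{lem}

\begin{proof}
We may assume that $H'=\langle H,\sigma\rangle$. By the projection formula, the transfer of $c_1(\sL)\cdot\bar\tau$ to $X_{H'}$ is a cup product with $(1+\sigma+\cdots+\sigma^{p-1})\bar\tau$. This is zero by \eqref{eq:norm}.
\end{proof}

We shall use purity in the following form. Let $X$ be a smooth variety over a field containing $k$. Removing a closed subset of codimension $\geq2$ changes neither $H^2(X,B)$ nor $J(X)$. If $X_0\subset X$ is a dense open subset, then $H^2_{X\setminus X_0}(X,B)$ is the direct sum, over the prime divisors $D\subset X\setminus X_0$, of the groups of sections of $B$ at the generic point of $D$. A section $\beta\in B^A$ at $D$ maps to $c_1(D)\cdot\beta$ in $H^2(X,B)$.

\begin{prop}\label{prop:obs}
Let $X$ be a smooth irreducible complex variety with a homomorphism $\chi\colon\pi_1(X)\to A$. Suppose that $\langle\chi_1,\ldots,\chi_4\rangle$ contains $0$ over a finite extension $F$ of $\C(X)$ of degree prime to $p$. Then $\eps_X\in J(X)$.
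\end{prop}

\begin{proof}
First let $F=\C(X)$. By Theorem~\ref{thm:Dwyer} there are a dense open subset $X_0\subset X$ and a lift $\rho\colon\pi_1(X_0)\to\U_5$ of $\chi$. Let $D\subset X\setminus X_0$ be a prime divisor, and let $\tau_D$ be the image under $\rho$ of a small loop around $D$. Since $\chi$ is unramified along $D$, we have $\tau_D\in N$. Since $\C$ contains all roots of unity, the inertia group at $D$ is central in the decomposition group. So the decomposition group fixes the class of $\tau_D$ in $\sC$. This class therefore determines a prime divisor $\tilde D\subset X_\sC$ which maps birationally onto $D$.

The reduction of $\rho$ modulo $Z$ trivializes $\eps_X$ over $X_0$, and so lifts it to $H^2_{X\setminus X_0}(X,B)$. The component of this lift at $D$ is computed on a small disc transversal to $D$. There it is the monodromy $\bar\tau_D$ of the trivialization, up to a universal sign. On the other hand, the cycle class of $\tilde D$ is the section of $\F_p[\sC]$ at $D$ given by the class of $\tau_D$, and this also maps to $\bar\tau_D$. Hence $\eps_X=\pm j\bigl(\sO(\sum_D\tilde D)\bigr)$.

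In general let $X'\to X$ be the normalization of $X$ in $F$. After removing a closed subset of codimension $\geq2$ from $X$, we may assume that $X'$ is smooth, and finite and flat over $X$. By the first case, $\eps_{X'}=j(\sL)$ for some $\sL\in\Pic(X'_\sC)$. The trace map from $X'$ to $X$ is natural in the coefficients and sends $c_1(\sL)$ to $c_1(\Nm\sL)$. So $[F:\C(X)]\,\eps_X=j(\Nm\sL)$, and the degree is invertible in $\F_p$.
\end{proof}

\section{A first example}\label{sec:ex}

We begin with a way of producing four characters from units. Let $X$ be a connected scheme, and let $a,c,f$ be units on $X$. Put $G=\U_3$.

Let $\xi$ be a unit on the $\F_p^2$-torsor $X(\sqrt[p]a,\sqrt[p]c)$, and let $b=\Nm\xi$ be its norm to $X$. The Kummer torsor of $\xi$ gives a torsor on $X$ under the wreath product $\F_p[\F_p^2]\rtimes\F_p^2$. The group $\U_4$ is the semidirect product of its upper right $2\times2$ block and $\langle e_{12},e_{34}\rangle=\F_p^2$. So the wreath product maps to $\U_4$, with $1\in\F_p[\F_p^2]$ going to $e_{23}$. We obtain a homomorphism
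\[
\rho'\colon\pi_1(X)\to\U_4\quad\text{with superdiagonal }(\chi_a,\chi_b,\chi_c).
\]
Add $\chi_f$ to the corner entry of the lower right $3\times3$ block of $\rho'$. This gives a homomorphism $\pi_1(X)\to G$, and so a $G$-torsor $X^\sharp\to X$.

Let $\eta$ be a unit on $X^\sharp$, and let $d=\Nm\eta$. Map $\F_p[G]\rtimes G$ to $\F_p^3\rtimes G=\U_4$ by sending $1\in\F_p[G]$ to the last basis vector. As before we obtain a homomorphism
\[
\rho''\colon\pi_1(X)\to\U_4\quad\text{with superdiagonal }(\chi_b,\chi_c,\chi_d),
\]
whose upper left $3\times3$ block is the homomorphism defining $X^\sharp$.

\begin{defn}
We call $(a,c,f,\xi,\eta)$ a \emph{norm datum} on $X$. We attach to it the homomorphism $\chi=(\chi_a,\chi_b,\chi_c,\chi_d)$.
\end{defn}

All the torsors in this construction commute with base change.

\begin{lem}\label{lem:datum}
For every norm datum, $\eps_X=\pm(\chi_a\cup\chi_f)\,e_{14}$.
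\end{lem}

\begin{proof}
Define a map $\pi_1(X)\to\bar\U_5$ by taking its first row from $\rho'$ and its lower right $4\times4$ block from $\rho''$. It lifts $\chi$. Its $(2,4)$ entry exceeds that of $\rho'$ by $\chi_f$. So it is multiplicative in every entry except $(1,4)$, where the defect is the cocycle $\pm\chi_a\cup\chi_f$.
\end{proof}

We now define the example. Let $\kappa$ be $k$ or $\C$. Let $a,c,t,f$ be indeterminates, and put
\[
K_0=\kappa(a,c,t),\qquad K=K_0(f),\qquad\xi=t+\sqrt[p]a+\sqrt[p]c.
\]
Then $b=\Nm\xi$ is an irreducible polynomial in $t$, so $\chi_a,\chi_b,\chi_c$ are linearly independent over $K_0$ and over $K$. Hence $(\Spec K)^\sharp=\Spec L$ for a Galois field extension $L/K$ with group $G$, and $\Hom(G,\F_p)$ is spanned by $\chi_b$ and $\chi_c$. Note that $\chi_b\cup\chi_c=0$. Let $T=R_{L/K}\G_m$, let $\eta$ be the tautological unit on $T_L$, and let $d=\Nm\eta$. Thus $T$ is the complement of the irreducible hypersurface $d=0$ in an affine space over $K$.

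Let $S$ be the Severi--Brauer variety over $K$ obtained from $\P^{p-1}$ over $K(\sqrt[p]a)$ by letting a generator of the Galois group act on the coordinates by
\[
(x_0,\ldots,x_{p-1})\longmapsto(x_1,\ldots,x_{p-1},fx_0).
\]
Its Brauer class is a non-zero multiple of $\chi_a\cup\chi_f$. Over any extension of $K$, the degree identifies the Picard group of $S$ with $\Z$ if this class is split, and with $p\Z$ otherwise \cite[Section 5.4]{GS}. The equations
\[
D\colon\ x_0\cdots x_{p-1}=0,\qquad\qquad\Phi\colon\ \sum_{i=0}^{p-1}f^{pi}\prod_{l\neq i}x_l^{p^2}=0
\]
are preserved up to scalars by the Galois action, so they define divisors on $S$. The divisor $D$ generates $\Pic(S)$, and $\Phi$ is linearly equivalent to $p(p-1)D$. The divisor $\Phi$ is geometrically integral. Indeed, it contains no coordinate hyperplane, and $x_i\mapsto1/x_i$ transforms it into a smooth Fermat hypersurface of dimension $p-2\geq1$. Put
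\[
Y=(S\setminus\Phi)\times_KT.
\]
This is an affine scheme carrying the norm datum $(a,c,f,\xi,\eta)$. Its $A$-torsor is connected, and $\Pic(Y)$ is cyclic of order $p(p-1)$, generated by $D$.

For $e\in K_0^*$ let $T_e\to T$ be the cover defined by $w^p=ed$.

\begin{lem}\label{lem:torus}
Let $K'$ be $K$ or $K(\sqrt[p]{ac^\lambda})$. There is an exact sequence, compatible with restriction from $K$ to $K'$,
\[
0\to\Pic(T_{e,K'})\to\Hom(G,\F_p)\xrightarrow{\ \psi\mapsto\psi\cup\chi_e\ }\Br(K')\to\Br(T_{e,K'}).
\]
If $\chi_a\neq0$ over $K'$, then $\chi_a\cup\chi_f$ is not split by the function field of $T_{e,K'}$.
\end{lem}

\begin{proof}
Over an algebraic closure $\bar K$ the variety $T_e$ is a split torus. Its group of units $\mathcal U$ is generated by $\bar K^*$, the conjugates $\eta_g$ of $\eta$, and $w$. The lattice $M=\mathcal U/\bar K^*$ lies in an exact sequence of $G$-modules $0\to\Z[G]\to M\to\F_p\to0$. By the Hochschild--Serre spectral sequence, $\Pic(T_{e,K'})=H^1(K',\mathcal U)$, and $H^2(K',\mathcal U)$ injects into $\Br(T_{e,K'})$.

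As $\chi_a,\chi_b,\chi_c$ are independent, $LK'/K'$ has group $G$. So
\[
H^1(K',M)=H^1(G,M)=\Hom(G,\F_p).
\]
The required sequence is now the cohomology sequence of $1\to\bar K^*\to\mathcal U\to M\to0$. To identify its connecting map, divide $\mathcal U$ and $M$ by the subgroup generated by the $\eta_g$. This leaves the extension of $\F_p$ by $\bar K^*$ generated by an invariant element $w$ with $w^p=e$. Its connecting map is cup product with $\chi_e$, up to sign.

Write $K'=K'_0(f)$ with $K_0'$ finite over $K_0$. The classes $\psi\cup\chi_e$ come from $K'_0$, whereas $\chi_a\cup\chi_f$ has residue $\pm\chi_a$ at $f=0$. This proves the last assertion, since the Brauer group of a smooth variety injects into that of its function field.
\end{proof}

\begin{prop}\label{prop:example}
We have $\eps_Y\notin J(Y)$.
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{$J(Y)$ is contained in the line spanned by $c_1(D)\,e_{25}$.}

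We go through the cases of Lemma~\ref{lem:stab}. In each case $Y_H$ is an open subset of $S\times_KT'$ for a connected cover $T'$ of $T$. So $\Pic(Y_H)$ is generated by $\Pic(T')$ and one line bundle on $S\times_KT'$ of minimal positive degree along $S$.

(i) Here $T'=T_{e,K'}$ with $e=b^\mu$ and $K'=K(\sqrt[p]{ac^\lambda})$. We have $\chi_b\cup\chi_b=\chi_c\cup\chi_b=0$ over $K$. So by Lemma~\ref{lem:torus} every line bundle on $T'$ comes from $T_e$. The bundle of minimal degree can be taken from $S_{K'}$. This is clear if $\lambda=0$, and follows from the last assertion of Lemma~\ref{lem:torus} if $\lambda\neq0$. Thus Lemma~\ref{lem:restricted} applies to each generator, and $j$ vanishes on $\Pic(Y_H)$.

(ii) Here $T'=T_{K'}$ with $K'\subset K(\sqrt[p]b,\sqrt[p]c)$. It is open in an affine space over $K'$, and the residue at $f=0$ shows that $\chi_a\cup\chi_f\neq0$ over $K'$. So $\Pic(Y_H)$ is generated by $D$, and Lemma~\ref{lem:restricted} applies again.

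(iii) Here $T'=T_e$ with $e=a^\lambda$. Since $\bar\tau\in B^A$, we have $j(\sL)=c_1(\Nm\sL)\cdot\bar\tau$. The norm maps $\Pic(T_e)$ to $\Pic(T)=0$. By Lemma~\ref{lem:torus} the bundle of minimal degree can be taken to be $D$, whose norm is $pD$. So $j$ vanishes on $\Pic(Y_H)$.

(iv) Here $\bar\tau\in\F_pe_{25}$, and $j(\sL)=c_1(\Nm\sL)\cdot\bar\tau$ is a multiple of $c_1(D)\,e_{25}$.

\medskip
\noindent\textbf{Step 2:} \emph{Reduction to $T$.}

The map $H^2(T,B)\to H^2(S\times T,B)$ is injective, by the Leray spectral sequence, because $S$ is geometrically simply connected. The $A$-torsor is connected over the generic point of $\Phi\times T$. So by purity the kernel of $H^2(S\times T,B)\to H^2(Y,B)$ is $c_1(\Phi)\cdot B^A$, which is zero since $\Phi\in p\Pic(S)$. Thus $H^2(T,B)\to H^2(Y,B)$ is injective.

In the same way $\chi_a\cup\chi_f$ is non-zero in $H^2(S,\F_p)$. It vanishes in $\Br(S)$, so by the Kummer sequence it is a non-zero multiple of $c_1(D)$.

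Suppose now that $\eps_Y\in J(Y)$. By Step 1 and Lemma~\ref{lem:datum}, there is $m\in\F_p$ such that
\[
(\chi_a\cup\chi_f)\,(e_{14}+me_{25})=0\quad\text{in }H^2(T,B).
\]

\medskip
\noindent\textbf{Step 3:} \emph{Residues.}

Consider the sequence $0\to\F_pe_{14}\oplus\F_pe_{25}\to B\to\F_p^3\to0$. Its connecting map is read off from \eqref{eq:action}. We find $u,v,w\in H^1(T,\F_p)$ with
\begin{align}
\chi_a\cup v-\chi_c\cup u&=\chi_a\cup\chi_f,\label{eq:first}\\
\chi_b\cup w-\chi_d\cup v&=m\,\chi_a\cup\chi_f.\label{eq:second}
\end{align}
Since $\Pic(T)=0$ and $\sO(T)^*=K^*\times d^{\Z}$, we have $H^1(T,\F_p)=H^1(K,\F_p)\oplus\F_p\chi_d$. Let $u_0,v_0$ be the components of $u,v$ in $H^1(K,\F_p)$.

The function field of the hypersurface $d=0$ is purely transcendental over $L$, and $\chi_b$ vanishes over $L$. Taking the residue of \eqref{eq:second} along this hypersurface, we see that $v_0$ vanishes over $L$. So $v_0$ is a linear combination of $\chi_b$ and $\chi_c$.

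Now evaluate \eqref{eq:first} at $1\in T(K)$, where $d=1$. This gives $\chi_a\cup v_0-\chi_c\cup u_0=\chi_a\cup\chi_f$ over $K$. Taking the residue at $f=0$, we find that $\chi_a$ is a multiple of $\chi_c$ over $K_0$. This is a contradiction.
\end{proof}

\section{Lifting the example to projective space}\label{sec:lift}

The units of a norm datum are easily extended from a closed subscheme of an affine scheme to a neighborhood of it. The point of the next proposition is to do so while keeping the class $\chi_a\cup\chi_f$ split.

\begin{prop}\label{prop:lift}
There is an affine open subset $X\subset\P^n_k$, $n\geq3$, with a norm datum $(a,c,f,\xi,\eta)$ such that:
\begin{enumerate}
\item $\chi_a\cup\chi_f$ vanishes in $\Br(X)$;
\item $\eps_{X_\C}\notin J(X_\C)$;
\item the $A$-torsor over $X_\C$ is connected;
\item every irreducible component of the hypersurface $\P^n_\C\setminus X_\C$ has degree divisible by $p$.
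\end{enumerate}
\end{prop}

\begin{proof}
Consider the scheme $Y$ of Section~\ref{sec:ex} with $\kappa=k$, and its cover $Y(\alpha)$, where $\alpha^p=a$. The divisor $\Phi$ contains every point at which two of the $x_i$ vanish. So the preimage of $D$ in $Y(\alpha)$ is the \emph{disjoint} union of the divisors $D_i\colon x_i=0$, and each $D_i$ maps isomorphically onto $D\subset Y$. Since $Y$ is affine, there is a function $z$ on $Y$ which agrees with $\alpha$ on $D_0$. We now have the following situation.
\begin{itemize}
\item $D$ is an effective Cartier divisor, and $\sO(mD)$ is trivial for some $m\geq1$.
\item $a-z^p$ lies in the ideal of $D$. The divisor $D_0$ is the section $\alpha=z$ over $D$, and $D_1=\gamma D_0$ for a deck transformation $\gamma$.
\item There is a section $g$ of $\sO(D_0-\gamma D_0)$ whose norm, a section of $\sO(D-D)=\sO$, equals $f$. Indeed one can take $g=x_1/x_0$.
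\end{itemize}
These data, together with the norm datum, descend to $Y_0=\Spec R$ for some finitely generated $k$-subalgebra $R\subset\sO(Y)$.

Choose a nowhere vanishing section $u$ of $\sO(mD)$ on $Y_0$, and generators $r_i$ of the algebra $R$. As $Y_0$ is affine, every section of $\sO(mD)$ is a sum of products of $m$ sections of $\sO(D)$. So we can find sections $s_0,\ldots,s_n$ of $\sO(D)$, with $n\geq3$ and with $s_0$ an equation of $D$, such that $u$ and all $r_iu$ are values at $(s_0,\ldots,s_n)$ of forms of degree $m$ over $k$. Let $X\subset\P^n_k$ be the locus where the form chosen for $u$ does not vanish. Then $(s_0:\cdots:s_n)$ is a closed immersion $Y_0\to X$. The first coordinate hyperplane $\Pi\subset X$ pulls back to $D$.

In what follows we repeatedly shrink $X$ by inverting a function which is a unit on $Y_0$. This keeps $X$ affine and $Y_0$ closed in $X$.

Extend $z$ to $X$, and extend $a-z^p$ to an element of the ideal of $\Pi$. This extends $a$, and we invert the extension. The equation $\alpha=z$ now defines a section $\Pi_0$ of the \'etale cover $X(\alpha)\to X$ over $\Pi$. It is a Cartier divisor on $X(\alpha)$ which pulls back to $D_0$. Extend $g$ to a section of $\sO(\Pi_0-\gamma\Pi_0)$ on the affine scheme $X(\alpha)$. Its norm is a function on $X$ which extends $f$, and we invert it. Finally extend $c$, then $\xi$, then $\eta$, each time inverting the norm to $X$. We obtain a norm datum on $X$ which extends the one on $Y_0$.

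By construction $f$ is a norm from $k(X)(\sqrt[p]a)$. So $\chi_a\cup\chi_f$ vanishes in $\Br(k(X))$, and hence in $\Br(X)$. This proves (1).

The scheme $Y$ of Section~\ref{sec:ex} with $\kappa=\C$ maps to $X_\C$, compatibly with the norm data. So (2) follows from Proposition~\ref{prop:example} and \eqref{eq:functorial}, and (3) holds because the torsor is connected over $Y$. Lastly, $\Pic(X_\C)$ is generated by $\Pi$, and its order is the greatest common divisor of the degrees in (4). It maps onto $\Pic(Y)$, which has order $p(p-1)$. This proves (4).
\end{proof}

\section{Sections of abelian schemes over conics}\label{sec:conic}

The proposition in this section is a version modulo $p$ of a theorem of Graber and Starr \cite{GrS}. We include a proof, which follows their idea. It uses three classical results.

\begin{itemize}
\item[(F1)] \emph{Theorem of the fixed part} \cite[4.1.2, 4.1.3, 4.4.3]{De}. In a smooth projective family over a smooth connected complex variety, the monodromy invariants in the rational cohomology of a fiber form a Hodge substructure which is independent of the fiber. For an abelian scheme, the invariants in $H_1$ come from a constant abelian subscheme.
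\item[(F2)] \emph{Lang--N\'eron theorem} \cite{LN}. If an abelian variety over the function field of a complex curve has no non-zero constant abelian subvariety, then its group of rational points is finitely generated.
\item[(F3)] \emph{Weil's extension theorem} \cite[8.4, Corollary 6]{BLR}. A rational section of an abelian scheme over a regular noetherian base is defined everywhere.
\end{itemize}

A complex point of a variety defined over a subfield $k_0\subset\C$ is \emph{generic over $k_0$} if it lies in no proper closed subset defined over $k_0$. We apply this term also to lines and conics, regarded as points of their parameter spaces, and we write $k_0(\cdot)$ for fields of definition.

\begin{prop}\label{prop:conic}
Let $V$ be a dense open subset of $\P^m_\C$, $m\geq2$, and let $\sA\to V$ be a projective abelian scheme. Let $k_0\subset\C$ be a countable subfield. Then there is a smooth conic $C\subset\P^m_\C$, generic over $k_0$, such that the maps
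\[
\pi_1(C\cap V)\to\pi_1(V)\qquad\text{and}\qquad\sA(V)\to\sA(C\cap V)/p\sA(C\cap V)
\]
are surjective.
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{The fixed part.}

Let $\sA_0\subset\sA$ be the constant abelian subscheme given by (F1), and let $\sA_1$ be a complement up to isogeny. Then $\sA/\sA_1$ is constant, so its sections over a rational curve are constant. Hence every section of $\sA$ over $C\cap V$ is the sum of a constant section of $\sA_0$ and a section of $\sA_1$. We may therefore replace $\sA$ by $\sA_1$, and assume that there are no monodromy invariants in $H_1$. Enlarge $k_0$ so that it is algebraically closed and $V$ and $\sA$ are defined over it.

Let $\Gamma$ be a line or a smooth conic such that $\pi_1(\Gamma\cap V)\to\pi_1(V)$ is surjective. Then $\sA$ has no constant part over $\Gamma$, so $\sA(\Gamma\cap V)$ is countable by (F2). It follows that
\begin{equation}\label{eq:rigid}
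\text{every section of $\sA$ over $\Gamma\cap V$ is defined over }\overline{k_0(\Gamma)}.
\end{equation}
Indeed, any other section would have uncountably many conjugates under $\Aut(\C/\overline{k_0(\Gamma)})$.

\medskip
\noindent\textbf{Step 2:} \emph{Pairs of lines.}

Let $o\in V$ be generic over $k_0$, and put $k_1=\overline{k_0(o)}$. Let $(\ell_1,\ell_2)$ be a pair of lines through $o$ which is generic over $k_1$. Each $\ell_i$ is a generic line over $k_0$, so $\pi_1(\ell_i\cap V)\to\pi_1(V)$ is surjective by the Zariski--Lefschetz theorem. Counting transcendence degrees, we see that $o$ is a generic point of $\ell_i$ over $\overline{k_0(\ell_i)}$. So by \eqref{eq:rigid}, a section over $\ell_i\cap V$ is determined by its value at $o$.

We claim that any sections $s_i\in\sA(\ell_i\cap V)$ with $s_1(o)=s_2(o)$ are the restrictions of a single section over $V$, defined over $k_1$. By \eqref{eq:rigid}, the common value is defined over both $\overline{k_1(\ell_1)}$ and $\overline{k_1(\ell_2)}$. These fields are algebraically independent over $k_1$, so the value is defined over $k_1$. An automorphism of $\C$ over $k_1(\ell_2)$ therefore takes $s_2$ to a section with the same value at $o$, and so fixes $s_2$. Thus $s_2$ is defined over $k_1(\ell_2)$.

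Since $\ell_2$ is the generic line through $o$, its function field over $k_1(\ell_2)$ is $k_1(\P^m)$. So $s_2$ is the restriction of a rational section over $V$, defined over $k_1$. By (F3) this section is regular. It agrees with $s_1$ at $o$, and hence on $\ell_1\cap V$. This proves the claim.

\medskip
\noindent\textbf{Step 3:} \emph{Smoothing.}

In the plane spanned by $\ell_1$ and $\ell_2$, let $q_0$ be an equation of $\ell_1\cup\ell_2$, and let $q$ be a quadratic form which is generic over $k_1(\ell_1,\ell_2)$. Let $k_2\supset k_1$ be a countable algebraically closed field of definition for these data. Consider the pencil $C_t\colon q_0=tq$.

Both lines meet the boundary of $V$ transversally, at smooth points of its divisorial part, and the node $o$ lies in $V$. So over a small disc around $t=0$, the total space of the family $C_t\cap V$ has its central fiber as a deformation retract. The same holds after a finite base change. The retraction of a nearby fiber collapses the vanishing cycle and is surjective on fundamental groups. Hence $\pi_1(C_t\cap V)\to\pi_1(V)$ is surjective for small $t$. Take $t_0$ small and transcendental over $k_2$, and put $C=C_{t_0}$. This conic is generic over $k_0$.

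Let $s\in\sA(C\cap V)$. By \eqref{eq:rigid} it is defined over a finite extension of $k_2(t_0)$. This extension is the function field of a smooth projective curve $\Gamma$ over $k_2$ which covers the $t$-line, and its embedding in $\C$ is a generic point $\gamma_0\in\Gamma(\C)$. Thus $s$ is the fiber at $\gamma_0$ of a rational section $\tilde s$ over the pull-back of our family to $\Gamma$.

Fix a point of $\Gamma$ over $t=0$. Near the fiber over this point, the total space is regular except at the node, where it has an equation $uv=w^e$. By (F3), $\tilde s$ is regular on the minimal resolution. It is constant on the exceptional chain of rational curves, since this chain maps to the abelian variety $\sA_o$. So $\tilde s$ is regular near the whole central fiber $(\ell_1\cup\ell_2)\cap V$. By Step 2, after subtracting a section over $V$ defined over $k_1$, we may assume that $\tilde s$ vanishes on this fiber.

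The finite \'etale cover $[p]^{-1}(\tilde s)$ then has a section over the central fiber. By the retraction it has a section over all nearby fibers. So $\tilde s$ is divisible by $p$ on the fiber over every nearby point $\gamma\in\Gamma(\C)$. Choose such a $\gamma$ generic over $k_2$. An automorphism of $\C$ over $k_2$ takes $\gamma$ to $\gamma_0$, and it follows that $s$ is divisible by $p$.
\end{proof}

\section{Function fields without the fourfold vanishing property}\label{sec:proof}

Let $X\subset\P^n$ be as in Proposition~\ref{prop:lift}. Until Proposition~\ref{prop:descent} we work over $\C$, and we write $X$ for $X_\C$. Let $\Delta=\P^n\setminus X$.

Call a line \emph{good} if it is not contained in $\Delta$ and meets every irreducible component of $\Delta$ transversally in at least one smooth point of $\Delta$. This is an open condition. The group $H_1(X,\Z)$ is generated by small loops around the components of $\Delta$, and $A$ is abelian. So by Proposition~\ref{prop:lift}(3), the $A$-torsor is connected over $\ell\cap X$ for every good line $\ell$.

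\begin{lem}\label{lem:good}
For a general point $o\in X$, the lines through $o$ which are not good form a closed subset of codimension $\geq2$ in the space $P\simeq\P^{n-1}$ of all lines through $o$.
\end{lem}

\begin{proof}
Take a general plane and a general point $o$ in it. By Bertini's theorem, $\Delta$ cuts out a reduced curve on the plane, and each component of $\Delta$ cuts out an irreducible curve. These have degree $\geq3$ by Proposition~\ref{prop:lift}(4). A line through $o$ in this plane is transversal to the curve except in at most one point. There it is either a simple tangent, or it passes through a singular point and is tangent to no branch. An irreducible plane curve of degree $\delta\geq3$ has multiplicity at most $\delta-1$ at each point. So in all cases the line retains a transversal intersection with each component, and it is good. Thus the closed set of bad lines misses a line in $P$, and so contains no hypersurface.
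\end{proof}

We fix such a point $o$. We may take it to be $k$-rational, since $k$-points are dense. Let $X^+$ be the blow-up of $X$ at $o$, with exceptional divisor $E$. The projection $\pi\colon X^+\to P$ is smooth, its fibers are the affine curves $\ell\cap X$, and $E$ is a section of it. The $A$-torsor is trivial over $E$. For a smooth conic $C\subset P$ put
\[
W_C=\pi^{-1}(C).
\]
This is a smooth rational surface which maps to $X$.

\begin{prop}\label{prop:surface}
There is a smooth conic $C\subset P$, generic over $k$, such that $\eps_{W_C}\notin J(W_C)$.
\end{prop}

\begin{proof}
Choose a dense open set $V\subset P$ of good lines with the following property. For every $H\subset A$, the family $X^+_H\to P$ is, over $V$, the complement of a finite \'etale divisor in a smooth projective family of curves. These curves are connected, and each family has a section lying over $E$. Let $\sA\to V$ be the product of their relative Jacobians.

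Let $C$ be the conic given by Proposition~\ref{prop:conic}, with $k_0$ the algebraic closure of $k$. By Lemma~\ref{lem:good} it consists of good lines. Put $W=W_C$.

\medskip
\noindent\textbf{Claim 1:} \emph{The map $\Pic(X^+_H)\to\Pic(W_H)/p$ is surjective for every $H$.}

Let $\sL\in\Pic(W_H)$. Restrict it to the generic fiber of $W_H\to C$, extend it to the smooth completion of this fiber, and subtract a multiple of the section so that its degree is $0$. By (F3) we get a section of the relative Jacobian over $C\cap V$. By the choice of $C$, it is the sum of a section which extends to $V$ and a multiple of $p$. Sections of the Jacobian are represented by line bundles, because the family of curves has a section. Also, line bundles extend from open subsets of smooth varieties. So modulo $p\Pic(W_H)$ and the image of $\Pic(X^+_H)$, we may assume that $\sL$ is trivial on the generic fiber.

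All fibers of $W_H\to C$ are smooth and connected. So $\sL$ is a sum of fibers, that is, it comes from $\Pic(C)$. The map $\Pic(P)\to\Pic(C)$ has cokernel of order $2$, and $p$ is odd. This proves Claim 1.

\medskip
\noindent\textbf{Claim 2:} \emph{The map $H^2(X^+,B)\to H^2(W,B)$ is injective.}

Let $\theta$ lie in the kernel. The sheaf $B$ is constant on $E\simeq P$, and the restriction $H^2(E,B)\to H^2(E\cap W,B)$ is multiplication by $2$ on $B$. So $\theta|_E=0$.

Over $V$ the map $\pi$ is a locally trivial fibration in affine curves, on each of which the $A$-torsor is connected. So there $\pi_*B$ is the constant sheaf $B^A$, the sheaf $R^1\pi_*B$ is locally constant and commutes with base change, and $R^2\pi_*B=0$. The Leray spectral sequence gives an exact sequence
\[
H^2(V,B^A)\to H^2(\pi^{-1}V,B)\to H^1(V,R^1\pi_*B).
\]
The last group injects into $H^1(C\cap V,R^1\pi_*B)$, because $\pi_1(C\cap V)\to\pi_1(V)$ is surjective. Hence the restriction of $\theta$ to $\pi^{-1}V$ comes from some $\theta_0\in H^2(V,B^A)$. As a vector space $B^A$ is a direct summand of $B$, so restriction to $E$ shows that $\theta_0=0$.

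Thus $\theta$ is supported on $\pi^{-1}(P\setminus V)$. For a prime divisor $Q\subset P\setminus V$, the divisor $\pi^*Q$ is reduced and irreducible. By Lemma~\ref{lem:good} the $A$-torsor is connected over its generic point. By purity, $\theta$ is a sum of classes $c_1(\pi^*Q)\cdot\beta$ with $\beta\in B^A$. So it comes from $H^2(P,B^A)$, and restricting to $E$ once more gives $\theta=0$. This proves Claim 2.

\medskip
Suppose that $\eps_W\in J(W)$. By Claim 1 there is $\sL\in\Pic(X^+_\sC)$ such that $\eps_{X^+}-j(\sL)$ vanishes on $W$. By Claim 2, $\eps_{X^+}=j(\sL)$. Restricting to $X^+\setminus E=X\setminus\{o\}$ and using purity, we get $\eps_X\in J(X)$. This contradicts Proposition~\ref{prop:lift}(2).
\end{proof}

This is enough for the field $\C(x,y)$. To obtain an example over $k$ we use the following form of Hilbert's irreducibility theorem \cite[Section 10.6]{Se}. It holds because a compact $p$-adic Lie group has open Frattini subgroup.

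\begin{itemize}
\item[(F4)] Let $\sM$ be a dense open subset of an affine space over a number field $k$, and let $\pi_1(\sM)\to\mathrm{GL}_r(\Q_p)$ be a continuous representation of its \'etale fundamental group. Then there is a point of $\sM(k)$ at which $G_k$ has the same image as $\pi_1(\sM)$.
\end{itemize}

\begin{prop}\label{prop:descent}
There is a conic $C\subset P$, defined over $k$ and isomorphic to $\P^1_k$, such that the complex surface $W=W_C$ satisfies $\eps_W\notin J(W)$.
\end{prop}

\begin{proof}
The $n$-tuples of binary quadratic forms which embed $\P^1$ in $P$ form an open subset $\sM$ of an affine space over $k$. For $\varphi\in\sM$ write $W_\varphi$ for the corresponding surface. The families $W_\varphi$ and $(W_\varphi)_\sC$ are defined over $k$. Use resolution of singularities and replace $\sM$ by a dense open $k$-subset. We may then assume that both families are topologically locally trivial, and that the second has a fiberwise compactification $\sW\to\sM$ which is smooth and projective. By Proposition~\ref{prop:surface}, there is still a point $\varphi_1\in\sM(\C)$ with $\eps_{W_{\varphi_1}}\notin J(W_{\varphi_1})$.

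On $\sM(\C)$ we have a morphism of local systems
\[
H^2(\sW_\varphi,\Z)\to H^2((W_\varphi)_\sC,\F_p)\to H^2(W_\varphi,B),
\]
and $\eps$ is a global section of the last one. By the Lefschetz theorem on $(1,1)$-classes, $J(W_\varphi)$ is the image of the group of integral classes of type $(1,1)$.

Apply (F4) to the representation on $H^2(\sW_\varphi,\Q_p(1))$, obtaining a point $\varphi_0\in\sM(k)$. A divisor class on $\sW_{\varphi_0}$ is fixed by an open subgroup of $G_k$. By the choice of $\varphi_0$, it therefore has finite orbit under monodromy. By (F1), applied on a finite cover of $\sM$, it remains of type $(1,1)$ under parallel transport. So if $\eps$ belonged to $J$ at $\varphi_0$, it would belong to $J$ at $\varphi_1$. Hence the image of $\varphi_0$ is the required conic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be as in Proposition~\ref{prop:descent}. The surface $W=W_C$ is defined over $k$. It is open in a projective line bundle over $\P^1_k$, so its function field over $k$ is $k(x,y)$. Let $a,b,c,d,f\in k(x,y)^*$ be the pull-backs of the corresponding units on $X$. By Proposition~\ref{prop:lift}(1), $\chi_a\cup\chi_f=0$ over $k(x,y)$. By Lemma~\ref{lem:datum} and Theorem~\ref{thm:Dwyer}, the Massey product is defined. This proves (1).

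Suppose that the product contains $0$ over a field $F$ as in (2). The extension $F$ and a lift of $\chi$ to $\U_5$ involve only finitely many elements of $K$. So we may assume that $K$ is finitely generated over $k$, and embed it in $\C$ over $k$. The tensor product of $F$ with $\C(x,y,t_1,\ldots,t_r)$ over $K(x,y,t_1,\ldots,t_r)$ has a factor of degree prime to $p$, and the product contains $0$ over this factor. Proposition~\ref{prop:obs} gives $\eps\in J$ on the complex variety $W\times\A^r$. Restricting to $W\times\{0\}$, we contradict Proposition~\ref{prop:descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
If (iii) holds, then $H^2(G_F,\F_p)=0$ by Tsen's theorem, and (i) follows. Clearly (i) implies (ii).

Suppose that $m=\trdeg(F/K)\geq2$. Write $F$ as the function field of a hypersurface of degree $\delta$ in $\P^{m+1}_K$. If $p\nmid\delta$, project from a point outside the hypersurface. If $p\mid\delta$, project from a smooth point on it. This exhibits $F$ as an extension of degree $\delta$ or $\delta-1$, prime to $p$, of a rational function field in $m$ variables over $K$. By Theorem~\ref{thm:main}, (ii) fails.
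\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Let $F/K$ be such an extension, of transcendence degree $m\geq3$. Choose a closed point on a smooth model, with residue field $K'$ and regular parameters $u_0,\ldots,u_{m-1}$. Put $x=u_1/u_0$ and $y=u_2/u_0$. The product of Theorem~\ref{thm:main} is defined over $k(x,y)$, and hence over $F$.

The order of vanishing at the chosen point is a discrete valuation of $F$. It is trivial on $k(x,y)$, and its residue field is a rational function field $F'=K'(x,y,t_1,\ldots,t_{m-3})$. The decomposition group maps onto $G_{F'}$, and this surjection splits because the residue characteristic is $0$. So a lift of $\chi$ to $\U_5$ over $F$ would give one over $F'$, contrary to Theorem~\ref{thm:main}.

(2) This field is a directed union of finite extensions of $\C(x,y)$ of degree prime to $p$. A lift of $\chi$ to $\U_5$ over it would be defined over one of them.
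\end{proof}

\section{Further directions}\label{sec:further}

Theorem~\ref{thm:classification} is a complete answer over algebraically closed ground fields of characteristic $0$. Over number fields we fall short by one variable. Vanishing holds in transcendence degree $0$ by \cite{HaW}, and it can fail in transcendence degree $2$ by Theorem~\ref{thm:main}.

\begin{question}
Let $p$ be odd. Does $\Q(\zeta_p)(x)$ have the vanishing fourfold Massey product property modulo $p$? What about $\F_q(x,y)$, where $q\equiv1\bmod p$?
\end{question}

To treat the first field by our method, one would restrict the example to a single line $\ell\cap X$ defined over $k$. This requires a rational point of $P$ at which the fiber of $\sA$ has no new rational points modulo $p$. Hilbert's irreducibility theorem does not provide one.

We have used that $p$ is odd in an essential way in \eqref{eq:norm}, and by \cite{MS1} our theorems are false for $p=2$. We prove nothing here about products of length at least five. In particular we do not answer the question in \cite{MTT} whether fivefold products modulo $2$ vanish over all fields.

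\begin{question}
Does $\C(x,y)$ have the vanishing $n$-fold Massey product property modulo $p$ for all $n\geq5$ and all primes $p$?
\end{question}

\end{document}
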